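\documentclass[conference,a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{co}{Corollary}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Property}
\newtheorem{pro}{Proposition}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ix}{I^{\oplus}_{\mu}}
\newcommand{\fn}{f^{\oplus n}}
\newcommand{\step}[2]{\stackrel{\mathrm{(#1)}}{#2}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Exponent Function for Computing the XOR of Many Instances\\
at Rates below the Information Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two terminals observe correlated memoryless sequences and communicate, with no
limit on the number of rounds, to find the XOR of $n$ values of a Boolean
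function $f$. The strong XOR lemma problem asks for the amount of communication
below which their advantage over guessing is exponentially small in $n$. We
determine this amount to first order in $n$, for every $f$ and every source. It
is $n$ times the information complexity of splitting $f$ into two XOR shares
without error, a quantity within one bit of the usual zero-error information
complexity. Above this rate the error probability vanishes. Below it, the
advantage obeys an exponential bound with a single-letter exponent, valid for
every $n$. The threshold for worst-case inputs follows. We also obtain a strong
XOR lemma with absolute constants when $n$ is at most exponential in the
information complexity. The proof adapts Oohama's recursive method from a
probability of correct decoding to a signed expectation.
\end{abstract}

\section{Interactive Computation of an XOR}

Fix finite alphabets $\cX$ and $\cY$, a distribution $\mu$ on $\cX\times\cY$,
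and a function $f:\cX\times\cY\to\{-1,+1\}$. Terminal~1 observes $X^n$ and
terminal~2 observes $Y^n$, where the pairs $(X_t,Y_t)$ are independent with law
$\mu$. Their task is to find
\[
\fn=\prod_{t=1}^n f(X_t,Y_t),
\]
the XOR of $n$ instances in multiplicative notation. Logarithms are natural,
$h$ is the binary entropy function, $\|\cdot\|$ is total variation distance,
and $N=|\cX||\cY|$.

A \emph{code} has messages $S_1,\dots,S_r$, each with a designated sender. The
message $S_i$ is a function of its sender's sequence and of $S^{i-1}$. At the
end, one designated terminal computes an estimate $\hat f\in\{-1,+1\}$ from its
own sequence and the transcript $S=S^r$. If $S$ takes $M$ values, the
\emph{rate} is $\frac1n\log M$. A $T$-bit protocol in the sense of
communication complexity is a code with $r=2T$ binary messages and $M\le2^T$:
let the terminals alternate, sending $0$ when it is not their turn. We call it
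a \emph{$T$-bit code}. The \emph{advantage} of a code is
\[
\E[\hat f\,\fn]=2\Pr\{\hat f=\fn\}-1 .
\]
Let $\Adv^{(n)}(R|\mu)$ be the largest advantage of a code of rate at most $R$.
Public or private coins do not increase it, since they can be fixed.

We next define the single-letter quantities. A \emph{scheme} $q$ consists of a
joint distribution of $X$, $Y$ and finitely many finite-valued messages
$U=(U_0,\dots,U_k)$, a partition of the indices into the set $\cA$ of messages
of terminal~1 and the set $\cB$ of messages of terminal~2, and two
\emph{shares} $a(X,U),\,b(Y,U)\in\{-1,+1\}$. With $U^i=(U_0,\dots,U_i)$, set
\begin{align*}
I(q)&=I_q(U;X|Y)+I_q(U;Y|X),\\
\Delta(q)&=D(q_{XY}\|\mu)+\sum_{i\in\cA}I_q(U_i;Y|XU^{i-1})
 +\sum_{i\in\cB}I_q(U_i;X|YU^{i-1}),\\
\rho(q)&=\E_q[f(X,Y)\,a(X,U)\,b(Y,U)].
\end{align*}
The \emph{error} of $q$ is $\Pr\{ab\ne f\}=(1-\rho(q))/2$. We call $q$ a
\emph{protocol} if $\Delta(q)=0$. This says that the inputs have law $\mu$ and
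that each message is generated from what its sender knows. Public coins can be
included as a first message independent of the inputs. Define
\[
\Ix(f,\varepsilon)=\inf\{I(q):\ q\text{ is a protocol with error at most }
\varepsilon\}.
\]
The same infimum restricted to $b\equiv1$, so that terminal~1 outputs the
value, is the usual internal information complexity $I_\mu(f,\varepsilon)$
\cite{br}. Outputs in the form of XOR shares are studied in \cite{flln}.

\begin{pr}\label{pr:basic}
\mbox{}
\begin{itemize}
\item[a)] $\Ix(f,\varepsilon)\le I_\mu(f,\varepsilon)\le
\Ix(f,\varepsilon)+\log2$.
\item[b)] $\Ix(f,\varepsilon)\to\Ix(f,0)$ as $\varepsilon\downarrow0$.
\end{itemize}
\end{pr}

Property~\ref{pr:basic} is proved in Appendix~\ref{ap:basic}.

The related task of computing all $n$ values of $f$ is well understood. Its
optimal rate is the information complexity, by Braverman and Rao \cite{br} and
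Ma and Ishwar \cite{mi}. Exponential bounds on the success probability were
proved in \cite{brwy,bw}, and Tyagi and Watanabe \cite{tw} proved the strong
converse at the optimal rate. These bounds are obtained by conditioning on
success. That step is useless for the XOR, where a coin toss succeeds with
probability $1/2$.

Strong XOR lemmas are known for particular lower bound methods, such as
discrepancy \cite{sh,lss}, for a bounded number of rounds \cite{yu,ir}, and, up
to logarithmic factors, for product sources \cite{ir}. For unrestricted
protocols and sources, the best results we know after \cite{bbcr} are the
following two. They are quoted for comparison and are not used below.

\begin{Th}[Iyer and Rao \cite{ir}]\label{th:ir}
If $C$ is large and every $C$-bit code has advantage less than $1/2$ for $f$,
then for some $T=\tilde\Omega(C\sqrt n)$ every $T$-bit code has advantage
$e^{-\Omega(n)}$ for $\fn$.
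\end{Th}

\begin{Th}[Sawettamalya and Yu \cite{sy}]\label{th:sy}
If computing $f$ with error probability $O(1/n)$ requires $I$ bits of
information, then computing $\fn$ with a constant error probability requires
$\Omega(n)(I-1-o(1))$ bits of information, and hence of communication.
\end{Th}

Theorem~\ref{th:ir} gives an exponentially small advantage, but only for
communication of order $\sqrt n$. Theorem~\ref{th:sy} is linear in $n$, but
concerns constant error and loses a constant factor. A linear bound cannot be
stated in terms of the distributional communication complexity of $f$
\cite{gkr}, so information complexity is the natural measure. To our knowledge
it has been open whether the advantage is exponentially small at rates
proportional to the information complexity, and at what rate the transition
occurs. Our aim is to answer both questions.

\section{Main Result}

For $R\ge0$ define the exponent function
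\[
F(R|\mu)=\inf_{q:\ \rho(q)>0}\left\{\max\left[\Delta(q),\
\frac{I(q)-R}{2}\right]+\log\frac1{\rho(q)}\right\}.
\]
The infimum is over all schemes. The source law and the Markov chains that
define a protocol are therefore not imposed, but are paid for through
$\Delta(q)$. Set
\[
\kappa(\delta)=4\delta^2+2\delta\log N+4h(\delta).
\]

\begin{pr}\label{pr:F}
\mbox{}
\begin{itemize}
\item[a)] If $0<\delta\le1/4$ and $R<\Ix(f,2\delta)-\kappa(\delta)$, then
$F(R|\mu)\ge2\delta^2$.
\item[b)] $F(R|\mu)>0$ if and only if $R<\Ix(f,0)$.
\end{itemize}
\end{pr}

Property~\ref{pr:F} is proved in Appendix~\ref{ap:F}. We can now state the main
theorem.

\begin{Th}\label{th:main}
For every $f$, $\mu$, $R\ge0$ and $n\ge1$,
\begin{equation}\label{eq:main}
\Adv^{(n)}(R|\mu)\le\exp\{-nF(R|\mu)\}.
\end{equation}
In particular, the advantage decays exponentially if $R<\Ix(f,0)$. If
$R>\Ix(f,0)$, then $\Adv^{(n)}(R|\mu)\to1$.
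\end{Th}

Let $D^{\mu}_{\varepsilon}(\fn)$ be the least $T$ for which some $T$-bit code
has error probability at most $\varepsilon$ under $\mu^n$. Let
$R_\varepsilon(\fn)$ be the least $T$ for which some $T$-bit code with public
coins has error probability at most $\varepsilon$ on every input.

\begin{co}\label{co:rate}
For every $\varepsilon\in(0,1/2)$,
\[
\lim_{n\to\infty}\frac{D^\mu_\varepsilon(\fn)}{n}=\frac{\Ix(f,0)}{\log2},
\qquad
\lim_{n\to\infty}\frac{R_\varepsilon(\fn)}{n}
=\sup_\mu\frac{\Ix(f,0)}{\log2}.
\]
At any smaller number of bits per instance, the average advantage (respectively,
the worst-case advantage) is exponentially small.
\end{co}

Two examples with uniform bits illustrate the role of the shares. For
$f=(-1)^{x+y}$ the threshold is $0$, although $I_\mu(f,0)=\log2$. For
$f=(-1)^{xy}$, every transcript of an error-free protocol must determine one of
the two inputs, so the threshold is $\log2$. This is the known threshold for
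the inner product \cite{cg}.

The function $\kappa$ depends on the alphabet sizes. The next theorem removes
this dependence at the price of an additive logarithm.

\begin{Th}\label{th:free}
There is an absolute constant $c$ with the following property. If
$\varepsilon\in(0,1/2)$ and some $T$-bit code, $T\ge1$, has advantage at least
$\exp(-\varepsilon^2n/128)$, then
\[
\Ix(f,\varepsilon)\le c\left[\frac{T/n+1}{\varepsilon}+\log(T+2)\right].
\]
\end{Th}

\begin{co}\label{co:strong}
Let $I=I_\mu(f,1/3)$.
\begin{itemize}
\item[a)] If $I\ge16$, then for every $n$, every code of rate at most $I/2$ has
advantage at most $\exp\{-nI^2/(32\log^2N)\}$.
\item[b)] There is an absolute constant $c_0>0$ such that, if $I\ge1/c_0$ and
$n\le e^{c_0I}$, then every $T$-bit code with $T\le c_0nI$ has advantage less
than $e^{-n/1152}$.
\end{itemize}
\end{co}

We do not claim that $F$ is the exact exponent. We also do not obtain an
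absolute constant in the exponent when $n>e^{c_0I}$ and $I\ll\log N$ hold
together. In that range the decay is still exponential, by part a), with an
exponent depending on $f$. A logarithmic loss of the same origin appears in the
direct product theorem of \cite{bw}.

The proof rests on Oohama's recursive method for the Wyner--Ziv problem
\cite{oh}. From it we take the auxiliary variables $(S,X^{t-1},Y_{t+1}^n)$, the
construction of a tilted law one letter at a time, with each factor chosen from
the preceding ones, and the replacement of Markov chains by divergence
penalties. In \cite{oh} the recursion acts on a product of positive factors.
Here it acts on a signed conditional expectation. Its absolute value defines
the tilt, and its signs at two consecutive steps become the two shares.
Splitting an advantage by conditioning on one input of each terminal is
familiar from \cite{yu,ir,sy}, and \cite{ir} also reweights the source. The new
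step is Lemma~\ref{lm:tilt}, which gives one tilted law under which the shares
are accurate at a typical letter. Lemma~\ref{lm:psi} then follows the entropy
calculations of \cite{tw}.

\section{Proof of the Main Result}

Fix a code of rate at most $R$ with advantage $e^{-n\gamma}>0$. The quantities
$F$ and $\Ix$ are unchanged when the terminals are interchanged, so we may
assume that terminal~1 computes $\hat f$. Let $P$ be the law of $(X^n,Y^n,S)$,
and let $\E$ denote expectation under $P$. Write $f_t=f(X_t,Y_t)$ and
\[
V_t=(S,X^t,Y_{t+1}^n),\qquad t=0,1,\dots,n.
\]

\begin{lm}\label{lm:markov}
If $Z$ is a function of $(V_t,Y^t)$, then
$\E[Z|V_t,X_{t+1}^n]=\E[Z|V_t]$.
\end{lm}

{\it Proof:} A transcript $s$ occurs exactly when each terminal's messages are
consistent with its own sequence. Hence
\[
P(x^n,y^n,s)=\alpha_s(x^n)\beta_s(y^n)\prod_{j=1}^n\mu(x_j,y_j)
\]
for indicator functions $\alpha_s,\beta_s$. For fixed $(s,x^t,y_{t+1}^n)$ this
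is a function of $y^t$ times a function of $x_{t+1}^n$. Thus $Y^t$ and
$X_{t+1}^n$ are independent given $V_t$. \done

Set $g_0=1$, and for $t=1,\dots,n$ define the following functions of $V_t$:
\[
g_t=\E[f_1\cdots f_t\,|\,V_t],\qquad
\Phi_t=\frac{|g_t|}{\E\big[\,|g_{t-1}|\ \big|\ V_t\big]},
\]
where $0/0=0$.

\begin{lm}\label{lm:rec}
For $t=1,\dots,n$ we have $0\le\Phi_t\le1$ and
\begin{align}
\E[g_{t-1}f_t\,|\,V_t,X_{t+1}^n]&=g_t,\label{eq:rec1}\\
\E[\Phi_1\cdots\Phi_t\,|\,V_t,X_{t+1}^n]&=|g_t|.\label{eq:rec2}
\end{align}
\end{lm}

{\it Proof:} The pair $(V_{t-1},X_t^n)$ determines $V_t$ and $f_t$. By
Lemma~\ref{lm:markov}, $\E[f_1\cdots f_{t-1}|V_{t-1},X_t^n]=g_{t-1}$. The tower
property gives $g_t=\E[g_{t-1}f_t|V_t]$. Therefore
$|g_t|\le\E[|g_{t-1}|\,|\,V_t]$, so $\Phi_t$ is well defined and lies in
$[0,1]$. Since $g_{t-1}f_t$ is a function of $(V_t,Y_t)$,
Lemma~\ref{lm:markov} gives (\ref{eq:rec1}).

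Equation (\ref{eq:rec2}) is trivial for $t=0$. If it holds for $t-1$, the tower
property gives
\[
\E[\Phi_1\cdots\Phi_t|V_t]=\Phi_t\,\E\big[|g_{t-1}|\,\big|\,V_t\big]=|g_t|.
\]
The product $\Phi_1\cdots\Phi_t$ is a function of $(V_t,Y^t)$, so
Lemma~\ref{lm:markov} completes the induction. \done

The estimate $\hat f$ is a function of $V_n=(S,X^n)$. Hence
\begin{equation}\label{eq:Cn}
e^{-n\gamma}=\E[\hat f g_n]\le\E|g_n|=\E[\Phi_1\cdots\Phi_n]=:C_n .
\end{equation}
We have bounded the signed advantage by the mean of a product of nonnegative
factors, and can now tilt. Define
\[
\tilde P=C_n^{-1}\,P\cdot\Phi_1\cdots\Phi_n,\qquad
d=\frac1nD(\tilde P\|P),
\]
and let $\tilde\E$ denote expectation under $\tilde P$. Put
$\xi_t=\sgn g_t$, with $\sgn0=1$.

\begin{lm}\label{lm:tilt}
For $t=1,\dots,n$,
\begin{equation}\label{eq:shares}
\tilde\E[f_t\,\xi_{t-1}\xi_t]=\tilde\E[\Phi_t].
\end{equation}
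Furthermore,
\begin{equation}\label{eq:budget}
d-\log\left(\frac1n\sum_{t=1}^n\tilde\E[f_t\,\xi_{t-1}\xi_t]\right)\le\gamma .
\end{equation}
\end{lm}

{\it Proof:} The product $\Phi_t\cdots\Phi_n$ is a function of
$(V_t,X_{t+1}^n)$, and hence also of $(V_{t-1},X_t^n)$. We have
\begin{align*}
C_n\tilde\E[f_t\,\xi_{t-1}\xi_t]
&\step{a}{=}\E\big[\,|g_{t-1}|\,\xi_{t-1}f_t\,\xi_t\,\Phi_t\cdots\Phi_n\big]
=\E\big[g_{t-1}f_t\,\xi_t\,\Phi_t\cdots\Phi_n\big]\\
&\step{b}{=}\E\big[\,|g_t|\,\Phi_t\cdots\Phi_n\big]
\step{c}{=}\E\big[(\Phi_1\cdots\Phi_t)\,\Phi_t\cdots\Phi_n\big]
=C_n\tilde\E[\Phi_t].
\end{align*}
In (a) we condition on $(V_{t-1},X_t^n)$ and use (\ref{eq:rec2}) at $t-1$. In
(b) and (c) we condition on $(V_t,X_{t+1}^n)$ and use (\ref{eq:rec1}) and
(\ref{eq:rec2}), respectively. This proves (\ref{eq:shares}).

By the definition of $\tilde P$, Jensen's inequality and (\ref{eq:Cn}),
\[
nd=\sum_{t=1}^n\tilde\E[\log\Phi_t]-\log C_n
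\le n\log\left(\frac1n\sum_{t=1}^n\tilde\E[\Phi_t]\right)+n\gamma .
\]
Together with (\ref{eq:shares}) this gives (\ref{eq:budget}). \done

We now form a scheme $q$. Let $(X^n,Y^n,S)$ have law $\tilde P$, let $J$ be
independent of it and uniform on $\{1,\dots,n\}$, and set
\[
X=X_J,\quad Y=Y_J,\quad U_0=(J,X^{J-1},Y_{J+1}^n),\quad U_i=S_i\ \ (1\le i\le r).
\]
Assign $U_0$ to terminal~1, and each other $U_i$ to the sender of $S_i$. Note
that $V_J$ is determined by $(X,U)$ and that $V_{J-1}$ is determined by
$(Y,U)$. We may therefore take the shares
\[
a=\xi_J,\qquad b=\xi_{J-1}.
\]
In the rest of this section all information measures refer to this tilted law.
Since $\tilde P\ll P$, each $S_i$ is still a function of its sender's sequence
and of $S^{i-1}$, and $nd=D(\tilde P_{X^nY^n}\|\mu^n)$.

\begin{lm}\label{lm:psi}
For $i=0,\dots,r$,
\begin{equation}\label{eq:psi}
\Psi_i:=nH(Y|XU^i)-H(Y^n|X^nS^i)=nH(X|YU^i)-H(X^n|Y^nS^i)\ge0,
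\end{equation}
where $S^0$ is empty. Moreover,
\begin{equation}\label{eq:zero}
nD(q_{XY}\|\mu)+n\max\{I(U_0;Y|X),\,I(U_0;X|Y)\}+\Psi_0\le nd .
\end{equation}
\end{lm}

{\it Proof:} The two expressions in (\ref{eq:psi}) agree, because
\begin{align*}
nH(X|YU^i)-nH(Y|XU^i)&=nH(X|U^i)-nH(Y|U^i)\\
&=\sum_{t=1}^n\big[H(X^tY_{t+1}^n|S^i)-H(X^{t-1}Y_t^n|S^i)\big]\\
&=H(X^n|S^i)-H(Y^n|S^i)=H(X^n|Y^nS^i)-H(Y^n|X^nS^i).
\end{align*}
They are nonnegative, because
\[
H(Y^n|X^nS^i)=\sum_tH(Y_t|X^nY_{t+1}^nS^i)\le\sum_tH(Y_t|X^tY_{t+1}^nS^i)
=nH(Y|XU^i).
\]
Next, using $H(X^n)\le nH(X)$,
\begin{align*}
nd&=n\E_q\log\frac1{\mu(X,Y)}-H(X^n)-H(Y^n|X^n)\\
&\ge n\E_q\log\frac1{\mu(X,Y)}-nH(X)-nH(Y|XU_0)+\Psi_0\\
&=nD(q_{XY}\|\mu)+nI(U_0;Y|X)+\Psi_0 .
\end{align*}
The same calculation with the second expression for $\Psi_0$ gives the other
half of (\ref{eq:zero}). \done

\begin{pro}\label{pro:core}
The scheme $q$ has $\rho(q)>0$ and satisfies
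\[
\Delta(q)\le d,\qquad I(U_0;X|Y)\le d,\qquad I(q)\le R+2d,\qquad
d+\log\frac1{\rho(q)}\le\gamma .
\]
\end{pro}

{\it Proof:} The last inequality is (\ref{eq:budget}), and $\rho(q)>0$ follows
from (\ref{eq:shares}), since every $\Phi_t$ is positive on the support of
$\tilde P$. The second inequality follows from (\ref{eq:zero}).

If $i\ge1$ and $i\in\cA$, then $I(S_i;Y^n|X^nS^{i-1})=0$. The first expression
in (\ref{eq:psi}) then gives
\[
nI(U_i;Y|XU^{i-1})=\Psi_{i-1}-\Psi_i .
\]
If $i\in\cB$, the second expression gives
$nI(U_i;X|YU^{i-1})=\Psi_{i-1}-\Psi_i$ in the same way. Summing over $i$ and
using (\ref{eq:zero}),
\[
n\Delta(q)=nD(q_{XY}\|\mu)+nI(U_0;Y|X)+\Psi_0-\Psi_r\le nd .
\]
Finally, by (\ref{eq:psi}) and (\ref{eq:zero}),
\[
nI(U;X|Y)=nI(U_0;X|Y)+\Psi_0-\Psi_r+I(S;X^n|Y^n)\le nd+I(S;X^n|Y^n),
\]
and likewise $nI(U;Y|X)\le nd+I(S;Y^n|X^n)$. In the chain rule for
$I(S;X^n|Y^n)+I(S;Y^n|X^n)$, the message $S_i$ contributes to only one of the
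two terms, and it contributes at most $H(S_i|S^{i-1})$. The sum is thus at most
$H(S)\le nR$. \done

{\it Proof of Theorem~\ref{th:main}:} A code with nonpositive advantage
satisfies (\ref{eq:main}) trivially. Otherwise, Proposition~\ref{pro:core}
gives
\[
F(R|\mu)\le d+\log\frac1{\rho(q)}\le\gamma,
\]
which is (\ref{eq:main}). Exponential decay for $R<\Ix(f,0)$ follows from
Property~\ref{pr:F}~b). The statement for $R>\Ix(f,0)$ is proved in
Appendix~\ref{ap:direct}. \done

{\it Proof of Corollary~\ref{co:rate}:} A $T$-bit code has rate at most
$(T/n)\log2$, and the worst-case advantage is at most the average advantage
under any $\mu^n$. Hence both lower bounds, and the exponential decay, follow
from Theorem~\ref{th:main}. Both upper bounds are proved in
Appendix~\ref{ap:direct}. \done

Theorem~\ref{th:free} is derived from Proposition~\ref{pro:core} in
Appendix~\ref{ap:free}.

\medskip
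{\it Proof of Corollary~\ref{co:strong}:} For a), take $\delta=I/(8\log N)$.
Since $I\le\log N$, we have $\delta\le1/8$ and $\kappa(\delta)<I/4+3$. By
Property~\ref{pr:basic}~a),
\[
\Ix(f,2\delta)-\kappa(\delta)>I-\log2-I/4-3\ge I/2 .
\]
Now apply Property~\ref{pr:F}~a) and (\ref{eq:main}).

For b), we may take $T=\lfloor c_0nI\rfloor\ge1$. Suppose the advantage is at
least $e^{-n/1152}$. Theorem~\ref{th:free} with $\varepsilon=1/3$, together
with $c_0I\ge1$ and $\log n\le c_0I$, gives
\[
I\le\log2+c\,[\,3(c_0I+1)+\log(3c_0nI)\,]\le(1+10c)\,c_0I .
\]
This is impossible if $c_0<1/(1+10c)$. \done

\appendix

\subsection{Proof of Property \ref{pr:basic}}\label{ap:basic}

The first inequality of part a) is immediate. For the second, terminal~2 sends
its share, which adds at most $\log2$ to $I(q)$.

Part b) is the analogue for shares of the continuity at zero error proved in
\cite{bgpw,dfhl}. As there, we append a verification stage. Let $\mu_*$ be the
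least positive value of $\mu$, and set
\[
\tau=\varepsilon^{1/(|\cX|+1)},\qquad\theta=(\mu_*\tau)^{|\cX|}.
\]
Let $p$ be a protocol with error at most $\varepsilon$. For each transcript $u$
of positive probability, the posterior has the form
$p(x,y|u)=\mu(x,y)\alpha(x)\beta(y)$. Form a bipartite graph on $\cX$ and $\cY$
by joining $x$ to $y$ when $p(x,y|u)\ge\tau$. On every edge,
$\tau\le\alpha(x)\beta(y)\le1/\mu_*$.

Suppose that $\mu(x,y)>0$ and that $x$ and $y$ lie in the same component. Take
a path $x=x_1,y_1,x_2,\dots,x_k,y_k=y$ with $k\le|\cX|$. Then
\[
p(x,y|u)=\mu(x,y)\,
\frac{\prod_{i=1}^k\alpha(x_i)\beta(y_i)}
{\prod_{i=1}^{k-1}\alpha(x_{i+1})\beta(y_i)}\ge(\mu_*\tau)^k\ge\theta .
\]
Call $u$ \emph{good} if the conditional error given $u$ is less than $\theta$.
For good $u$, the shares are correct on every such pair $(x,y)$.

Extend $p$ as follows. Each terminal announces the component of its input. Let
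$\mathcal E$ be the event that the two components differ or that $u$ is not
good. On $\mathcal E$, both terminals reveal their inputs and use the shares
$a=f$, $b=1$. Otherwise they keep their shares. The new protocol has no error.
The components can differ only if $(X,Y)$ is not an edge, so Markov's
inequality gives
\[
\Pr\{\mathcal E\}\le\zeta:=N\tau+\varepsilon/\theta,
\]
and $\zeta\to0$ as $\varepsilon\to0$. The added messages $U'$ are a function of
$(X,Y,U)$. Outside $\mathcal E$ they are determined by $(X,U)$, and also by
$(Y,U)$. For $\zeta\le1/2$ the added information is therefore at most
\[
H(U'|YU)+H(U'|XU)\le2h(\zeta)+\zeta\log N .
\]
Thus $\Ix(f,\varepsilon)\le\Ix(f,0)\le\Ix(f,\varepsilon)+2h(\zeta)+\zeta\log N$.
\done

\subsection{Proof of Property \ref{pr:F}}\label{ap:F}

To a scheme $q$ associate the protocol with the same shares and with law
\begin{equation}\label{eq:p}
p(x,y,u)=\mu(x,y)\prod_{i\in\cA}q(u_i|x,u^{i-1})\prod_{i\in\cB}q(u_i|y,u^{i-1}),
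\end{equation}
where undefined conditional laws are taken to be uniform. The chain rule gives
$D(q\|p)=\Delta(q)$.

Suppose that $F(R|\mu)<2\delta^2$. Then some $q$ has
\[
\Delta(q)<2\delta^2,\qquad I(q)<R+4\delta^2,\qquad
\rho(q)>e^{-2\delta^2}\ge1-2\delta^2 .
\]
By Pinsker's inequality, $\|p-q\|\le\delta$. The error of $p$ is thus at most
$\delta^2+\delta\le2\delta$.

We can write $p=(1-\delta)m+\delta p'$ and $q=(1-\delta)m+\delta q'$ for some
distributions $m,p',q'$. For any function $V$ of $(X,Y,U)$, both $H_p(X|V)$ and
$H_q(X|V)$ then exceed $(1-\delta)H_m(X|V)$ by an amount between $0$ and
$\delta\log|\cX|+h(\delta)$. The same holds with $Y$ in place of $X$. Applying
this to the four terms of
\[
I(q)=H(X|Y)-H(X|YU)+H(Y|X)-H(Y|XU)
\]
gives $I(p)\le I(q)+2\delta\log N+4h(\delta)<R+\kappa(\delta)$. Hence
$\Ix(f,2\delta)<R+\kappa(\delta)$, which proves part a).

If $R<\Ix(f,0)$, the hypothesis of part a) holds for small $\delta$, by
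Property~\ref{pr:basic}~b). If $R\ge\Ix(f,0)$, error-free protocols show that
$F(R|\mu)=0$. This proves part b). \done

\subsection{The Direct Part}\label{ap:direct}

This part uses the standard simulation of protocols \cite{br,mi}. The two
sampling procedures below are from \cite{br} and \cite{ho}. We include the
short proofs.

\begin{lm}\label{lm:sample}
Suppose one terminal knows a distribution $Q$ and the other knows a
distribution $Q'$, both on a finite set $\mathcal V$, and they share public
coins. The first can draw $V\sim Q$ so that the second obtains the same value,
\begin{itemize}
\item[a)] with no communication, except with probability $2\|Q-Q'\|$;
\item[b)] with one message taking $\lceil e^K/\eta^2\rceil$ values, except with
probability $2\eta+\Pr\{Q(V)>e^KQ'(V)\}$, for any $K\ge0$ and $\eta\in(0,1)$.
\end{itemize}
\end{lm}

{\it Proof:} Let $(v_k,\theta_k)$, $k\ge1$, be public independent uniform
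points of $\mathcal V\times[0,1]$. The first terminal takes the first $k$ with
$\theta_k<Q(v_k)$. Then $V=v_k$ has law $Q$.

For a), the second terminal does the same with $Q'$. The two indices agree with
probability $(1-\|Q-Q'\|)/(1+\|Q-Q'\|)\ge1-2\|Q-Q'\|$.

For b), the first terminal sends a public random hash of $k$. The second looks
for a match among the indices $l\le|\mathcal V|/\eta$ with
$\theta_l<e^KQ'(v_l)$. There are at most $e^K/\eta$ such indices on average, so
a false match has probability at most $\eta$. Since $k$ has mean
$|\mathcal V|$, it exceeds $|\mathcal V|/\eta$ with probability at most $\eta$.
If it does not, and $Q(V)\le e^KQ'(V)$, then $k$ is among these indices. \done

Fix $R>\Ix(f,0)$ and an error-free protocol $p$ with $I(p)<R$. We simulate $p$
independently at the $n$ letters, one message at a time. For $i\in\cA$, apply
Lemma~\ref{lm:sample}~b) with $\eta=1/n$ and
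\[
Q=\prod_tp(u_{i,t}|x_t,u_t^{i-1}),\qquad Q'=\prod_tp(u_{i,t}|y_t,u_t^{i-1}),
\qquad K=n\big[I_p(U_i;X|YU^{i-1})+\beta\big],
\]
where $\beta>0$ is small. Treat $i\in\cB$ symmetrically.

Fix inputs whose joint type is supported in the support of $\mu$ and is
sufficiently close to $\mu$. In a run without sampling failures,
$\log(Q/Q')$ is a sum of $n$ independent bounded terms with total mean at most
$K-n\beta/2$. By Chebyshev's inequality and a union bound, the simulation fails
with probability $o(1)$, uniformly over these inputs. When it succeeds,
\[
\fn=\prod_ta(x_t,u_t)\cdot\prod_tb(y_t,u_t),
\]
so one more bit from terminal~2 gives terminal~1 the answer. The mutual
informations in the thresholds $K$ add up to $I(p)$. For small $\beta$ and
large $n$, fewer than $nR/\log2$ bits are therefore sent. Under $\mu^n$ the
inputs are of the stated kind with probability tending to one. Fixing the coins
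proves the direct part of Theorem~\ref{th:main} and the first upper bound of
Corollary~\ref{co:rate}.

For worst-case inputs, fix $R>\sup_\mu\Ix(f,0)$ and a small $\omega>0$. Append
$\lceil\omega n\rceil$ public copies of every pair $(x,y)$. Their contribution
to the XOR is known. The joint type now lies in a fixed compact set of strictly
positive distributions. By the preceding argument, each point of this set has a
neighborhood on which one simulation of rate below $R$ succeeds. Choose a
finite subcover. The terminals exchange their inputs at $\lceil\sqrt n\rceil$
public random positions. With probability $1-o(1)$ this estimates the type to
within a Lebesgue number of the cover, and so identifies a neighborhood that
contains it. They then run the corresponding simulation. The total rate is at
most $(1+N\omega)R+o(1)$, and $\omega$ is arbitrary. \done

\subsection{Proof of Theorem \ref{th:free}}\label{ap:free}

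We run the protocol (\ref{eq:p}) and stop it if it begins to reveal too much.
This is the information odometer of Braverman and Weinstein \cite{bw}, and the
test in Step~2 is modeled on theirs. We give a self-contained version.

Put $\delta=\varepsilon/16$, so that $\gamma\le2\delta^2$. Take $q$ from
Proposition~\ref{pro:core} and $p$ from (\ref{eq:p}). Then $d\le2\delta^2$,
$\|p-q\|\le\delta$, the error of $q$ is at most $\delta^2$, and
$I(q)\le T/n+1$. The $r=2T$ messages after $U_0$ are bits.

\medskip
{\it Step 1: Slowing the protocol down.}
Let $L=\lceil36\log(r+2)\rceil$ and $m=rL$. Before each $U_i$ with $i\ge1$,
insert $L$ \emph{noisy bits} from the same sender, each equal to $U_i$ with
probability $2/3$, independently. Call the resulting laws $\bar q$ and
$\bar p$. Then $I(\bar q)=I(q)$ and $\|\bar p-\bar q\|\le\delta$.

Each terminal has a law for $U_i$, namely the conditional law under $q$ given
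its own input and $U^{i-1}$, and updates it by Bayes' rule on the noisy bits.
For $j=1,\dots,m$, let $\sigma_j$ and $\sigma'_j$ be the resulting
probabilities, for the sender and the receiver, that the $j$th noisy bit is
$1$. Both lie in $[1/3,2/3]$. Under $\bar p$ every message is drawn from its
sender's law. Set $w_j=|\sigma_j-\sigma'_j|$.

Let $\sigma''_j$ be the corresponding probability under $\bar q$ given both
inputs and all earlier messages. For binary laws, Pinsker's inequality gives
\[
w_j^2\le2(\sigma''_j-\sigma_j)^2+2(\sigma''_j-\sigma'_j)^2
\le D(\sigma''_j\|\sigma_j)+D(\sigma''_j\|\sigma'_j).
\]
The $\bar q$-expectations of the last two terms are terms of the chain rule
expansion of $I(\bar q)$. Hence
\begin{equation}\label{eq:w}
\E_{\bar q}\sum_{j=1}^mw_j^2\le I(q).
\end{equation}

{\it Step 2: The protocol $\pi$.}
Let $K=(I(q)+1)/\varepsilon$. The terminals sample $U_0$ without communication
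by Lemma~\ref{lm:sample}~a), using $q_{U_0|X}$ and $q_{U_0|Y}$. Each then
follows $\bar p$ with its own sample.

Before the $j$th noisy bit, a public coin calls for a \emph{test} with
probability $1/K$. In a test, the sender transmits a number $Z$ with density
$\nu(z)=\max\{0,1-|z-\sigma_j|\}$. The receiver answers ``stop'' if
$|Z-\sigma'_j|>1$, and ``continue'' otherwise. Given the past, $\pi$ therefore
stops at step $j$ with probability $w_j^2/(2K)$. After a stop, all messages and
shares are constant.

All alphabets can be made finite. The coins for $U_0$ matter only through the
finite table of samples that they assign to the inputs. The number $Z$ can be
quantized at the finitely many possible values of $\sigma'_j\pm1$, which can
only lower the information bounds below.

\medskip
{\it Step 3: The error of $\pi$.}
Both $I_q(U_0;Y|X)$ and $I_q(U_0;X|Y)$ are at most $2\delta^2$. By Pinsker's
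inequality and the triangle inequality through $q_{U_0|XY}$, the mean of
$\|q_{U_0|X}-q_{U_0|Y}\|$ is at most $2\delta$ under $q_{XY}$. It is thus at
most $3\delta$ under $\mu$, and the two samples of $U_0$ differ with
probability at most $6\delta$.

If both terminals used the sample of terminal~1, the run without tests would
have law $\bar p$. Given that run, the probability of a stop or of wrong shares
is at most
\[
\min\Big\{1,\ \mathbf 1\{ab\ne f\}+\sum_jw_j^2/(2K)\Big\}.
\]
Replacing $\bar p$ by $\bar q$ changes the mean of this quantity by at most
$\delta$. By (\ref{eq:w}), the error of $\pi$ is at most
\[
6\delta+\delta+\delta^2+\frac{I(q)}{2K}\le\varepsilon .
\]

{\it Step 4: The information of $\pi$.}
Each message of a protocol contributes to $I(\pi)$ at most the mean divergence
between its sender's law and any prediction available to its receiver. The
following bounds hold whether or not the samples of $U_0$ agree. Let $\Sigma$
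be the mean under $\pi$ of the sum of $w_j^2$ over the steps that are reached.
The probability of a stop equals $\Sigma/(2K)$, so $\Sigma\le2K$.

\emph{Noisy bits.} We have
$D(\sigma_j\|\sigma'_j)\le w_j^2/(\sigma'_j(1-\sigma'_j))\le\frac92w_j^2$.
These bits contribute at most $9K$.

\emph{Tests.} Write $w=w_j$ and $\nu'(z)=\max\{0,1-|z-\sigma'_j|\}$, so that
$|\nu-\nu'|\le w$. The receiver predicts $Z$ by the density
$(\nu'+1/m)/(1+3/m)$ on $[-1,2]$. The divergence is at most
\[
\frac3m+\int\nu\log\frac{\nu}{\nu'+1/m}.
\]
The integral is nonpositive if $w=0$. For $w>0$, let $G=\{\nu'\ge w\}$. On $G$
the integrand is at most $(\nu-\nu')+(\nu-\nu')^2/\nu'$, whose integral over
$G$ is at most $w^2+2w^2\log(1/w)$. The set $\{\nu>0\}\setminus G$ has length
$2w$, and on it $\nu\le2w\le1$. It contributes at most $4w^2\log m$. Since
$w^2\log(1/w)\le w^2\log m+1/m$, the divergence is at most $5/m+7w^2\log m$.
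Tests occur with probability $1/K$, so together they contribute at most
\[
\frac{5+7\Sigma\log m}{K}\le5+14\log m .
\]

\emph{Answers.} Predict ``stop'' with probability $1/m$. There are at most $m$
answers and at most one stop, so the answers contribute at most $2+\log m$.

\emph{The bits $U_i$.} By Hoeffding's inequality, the majority of the $L$ noisy
bits fails to equal $U_i$ with probability at most
$e^{-L/18}\le\eta:=(r+2)^{-2}$. Predict the majority with probability $1-\eta$.
These bits contribute at most $r[\eta\log(1/\eta)+2\eta]\le2$.

Adding the four bounds gives
\[
\Ix(f,\varepsilon)\le I(\pi)\le9K+15\log m+9 .
\]
Since $K\le(T/n+2)/\varepsilon$ and $\log m=O(\log(T+2))$, the theorem follows.
\done

\begin{thebibliography}{99}
\bibitem{br} M.~Braverman and A.~Rao, ``Information equals amortized
communication,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~10, 2014.
\bibitem{flln} L.~Fontes, S.~Laplante, M.~Lauri\`ere, and A.~Nolin, ``The
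communication complexity of functions with large outputs,'' in \emph{Proc.
SIROCCO}, 2023.
\bibitem{mi} N.~Ma and P.~Ishwar, ``Some results on distributed source coding
for interactive function computation,'' \emph{IEEE Trans. Inf. Theory},
vol.~57, no.~9, 2011.
\bibitem{brwy} M.~Braverman, A.~Rao, O.~Weinstein, and A.~Yehudayoff, ``Direct
products in communication complexity,'' in \emph{Proc. FOCS}, 2013.
\bibitem{bw} M.~Braverman and O.~Weinstein, ``An interactive information
odometer and applications,'' in \emph{Proc. STOC}, 2015.
\bibitem{tw} H.~Tyagi and S.~Watanabe, ``Strong converse using change of
measure arguments,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~2, 2020.
\bibitem{sh} R.~Shaltiel, ``Towards proving strong direct product theorems,''
\emph{Computational Complexity}, vol.~12, 2003.
\bibitem{lss} T.~Lee, A.~Shraibman, and R.~\v{S}palek, ``A direct product
theorem for discrepancy,'' in \emph{Proc. CCC}, 2008.
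\bibitem{yu} H.~Yu, ``Strong XOR lemma for communication with bounded rounds,''
in \emph{Proc. FOCS}, 2022.
\bibitem{ir} S.~Iyer and A.~Rao, ``XOR lemmas for communication via marginal
information,'' in \emph{Proc. STOC}, 2024.
\bibitem{bbcr} B.~Barak, M.~Braverman, X.~Chen, and A.~Rao, ``How to compress
interactive communication,'' in \emph{Proc. STOC}, 2010.
\bibitem{sy} P.~Sawettamalya and H.~Yu, ``Strong XOR lemma for information
complexity,'' in \emph{Proc. STOC}, 2025.
\bibitem{gkr} A.~Ganor, G.~Kol, and R.~Raz, ``Exponential separation of
information and communication for Boolean functions,'' \emph{J. ACM}, vol.~63,
no.~5, 2016.
\bibitem{cg} B.~Chor and O.~Goldreich, ``Unbiased bits from sources of weak
randomness and probabilistic communication complexity,'' \emph{SIAM J.
Comput.}, vol.~17, no.~2, 1988.
\bibitem{oh} Y.~Oohama, ``Exponent function for source coding with side
information at the decoder at rates below the rate distortion function,'' arXiv
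preprint, Jan. 2016. See also ``Exponential strong converse for source coding
with side information at the decoder,'' \emph{Entropy}, vol.~20, 2018.
\bibitem{bgpw} M.~Braverman, A.~Garg, D.~Pankratov, and O.~Weinstein, ``From
information to exact communication,'' in \emph{Proc. STOC}, 2013.
\bibitem{dfhl} Y.~Dagan, Y.~Filmus, H.~Hatami, and Y.~Li, ``Trading information
complexity for error,'' \emph{Theory of Computing}, vol.~14, 2018.
\bibitem{ho} T.~Holenstein, ``Parallel repetition: simplification and the
no-signaling case,'' \emph{Theory of Computing}, vol.~5, 2009.
\end{thebibliography}

\end{document}
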